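\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cptops}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title{Deformation by real group cocycles can change K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yamashita proved that the K-groups of a C$^*$-algebra with a coaction of a discrete group are unchanged under deformation by a real $2$-cocycle, provided that the group satisfies the Baum--Connes conjecture with coefficients. We show that the statement is false without this proviso, even for twisted group algebras. There are a finitely generated group $G$ and an integer valued $2$-cocycle $\omega_0$ such that the K-groups of the reduced algebra of $G$ twisted by $e^{i\theta\omega_0}$ take continuum many isomorphism types as $\theta$ runs through any open interval.
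\end{abstract}

\maketitle

\section{Introduction}

The noncommutative tori all have the K-groups of the ordinary torus, by the computation of Pimsner and Voiculescu~\cite{PV}. Rieffel extended this stability to deformations by actions of $\R^n$~\cite{Rie}. Echterhoff, L\"uck, Phillips, and Walters extended it to the reduced twisted algebras $C^*_{r,\omega}(\Gamma)$ of groups satisfying the Baum--Connes conjecture with coefficients~\cite{ELPW}.

Yamashita~\cite{Yam} defined the deformation $A_\omega$ of any C$^*$-algebra $A$ with a coaction of $C^*_r(\Gamma)$. His main theorem says that, under the same hypothesis on $\Gamma$,
\begin{equation}\label{eq:invariance}
K_*(A_\omega)\simeq K_*(A)\quad\text{whenever $\omega=e^{i\omega_0}$ for a real $2$-cocycle $\omega_0$.}
\end{equation}
There are now versions for locally compact groups by Bhowmick, Neshveyev, and Sangha~\cite{BNS}, for other completions by Buss and Echterhoff~\cite{BE}, and for transformation groups and ample groupoids by Gillaspy~\cite{Gil} and B\"onicke~\cite{Bon}. Each of them assumes a form of the Baum--Connes conjecture. Since~\eqref{eq:invariance} does not involve the assembly map, it is natural to ask whether it holds for every discrete group.

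Our main result (Theorem~\ref{thm:main}) answers this in the negative, already for $A=C^*_r(G)$. We construct a finitely generated group $G$ and a $\Z$-valued $2$-cocycle $\omega_0$ such that, for $\omega^\theta=e^{i\theta\omega_0}$ and $\theta$ in any open interval, the groups $K_0(C^*_{r,\omega^\theta}(G))$ fall into continuum many isomorphism classes. The same holds for $K_1$.

The closest earlier work consists of the counterexamples to the Baum--Connes conjecture. Higson, Lafforgue, and Skandalis obtained examples with coefficients from expanders~\cite{HLS}. Recently OpenAI~\cite{OA1} produced a projection of irrational trace in a reduced group algebra, and Yu~\cite{Yu} refined the construction to prescribe the trace. Their device is to impose linear codes on the expanders inside a small cancellation group, which forces a spectral gap. We use the same device in Sections~\ref{sec:codes} and~\ref{sec:gap}, and prove what we need of it. A failure of the assembly map does not by itself distinguish two K-groups as abstract groups, and we cannot compute these groups. What we add is the following.
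\begin{itemize}
\item The cocycle switches the individual expanders on or off as $\theta$ varies.
\item The $m$-th relator graph is made of $3^m$ expanders, arranged so that the class $x$ of the resulting projection satisfies $x=\nu[1]$ in the $3$-adic completion of $K_0$. The number $\nu\in\Z_3$ records which expanders are on.
\item An approximation by hyperbolic groups shows that this equation determines $\nu$. A countable group can then account for only countably many values of $\nu$.
\end{itemize}

The group $G$ has torsion. In Theorem~\ref{thm:torsion-free} we obtain torsion-free examples, with a weaker conclusion, from a second result of OpenAI~\cite{OA2}. Theorem~\ref{thm:main} does not depend on any statement of the preprints~\cite{OA1,OA2,Yu}.

\section{Preliminaries}

\subsection{Twisted crossed products}

Let a discrete group $\Gamma$ act on a unital C$^*$-algebra $B$, and let $\omega$ be a $\mathrm{U}(1)$-valued $2$-cocycle. The reduced twisted crossed product $B\rtimes_{r,\omega}\Gamma$ is generated by $B$ and unitaries $u_g$ which implement the action and satisfy $u_gu_h=\omega(g,h)u_{gh}$. It is the $\omega$-deformation of $B\rtimes_r\Gamma$ for the dual coaction~\cite[Section~3.1]{Yam}. Its stabilization is isomorphic to an ordinary reduced crossed product of $B\otimes\cptops$, by an isomorphism which is the identity on $B\otimes\cptops$~\cite{PR}. If $\Gamma$ acts on a group $H$ and $\omega$ is pulled back to $H\rtimes\Gamma$, then $C^*_{r,\omega}(H\rtimes\Gamma)=C^*_r(H)\rtimes_{r,\omega}\Gamma$.

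\subsection{An invariant of abelian groups}\label{sec:invariant}

For an abelian group $K$, the completion $\hat K=\varprojlim K/3^jK$ is a module over the ring $\Z_3$ of $3$-adic integers. Write $\hat x$ for the image of $x\in K$, and put
\[
\Sigma(K)=\{\nu\in\Z_3\mid \hat x=\nu\hat y\text{ for some $x,y\in K$ with $\hat y$ of infinite order}\}.
\]
An element of infinite order has zero annihilator in $\Z_3$, so the pair $(x,y)$ determines $\nu$. Hence $\Sigma(K)$ is countable if $K$ is. Clearly $\Sigma(K)$ depends only on the isomorphism class of $K$, and $\Sigma(K)\subset\Sigma(K\oplus K')$.

\subsection{Graphical small cancellation}

Let $(\Theta_m)_{m\in I}$ be finite connected bipartite graphs of girth greater than $100$, with only finitely many of each girth. Put $\eps(\Theta)=\girth(\Theta)/100$. Suppose that the edges are directed and labelled by a finite set $S$, so that each path reads a word in $S^{\pm}=S\sqcup S^{-1}$. We assume the condition $C'(1/100)$: paths without backtracking read reduced words, and if such a path in $\Theta_m$ has length at least $\eps(\Theta_m)$, no other path in any of the graphs reads the same word.

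Let $\Gamma$ be the quotient of the free group $F(S)$ by the words read on closed paths. Its Cayley graph, with an edge $(v,s)$ from $v$ to $vs$ for $s\in S$, is bipartite. We use the following known facts. In a diagram, an \emph{arc} is a maximal path whose inner vertices have degree two.

\begin{enumerate}
\item[(S1)] Label preserving maps from $\Theta_m$ to the Cayley graph are isometric embeddings with convex image~\cite[Lemma~2.15]{GS}. We fix one whose image contains $e$, and call the translates $g\Theta_m$ \emph{copies}. By $C'(1/100)$, distinct pairs $(g,m)$ give distinct copies. Moreover a path without backtracking in two distinct copies $\Theta$, $\Theta'$ is shorter than both $\eps(\Theta)$ and $\eps(\Theta')$.
\item[(S2)] A simple closed path bounds a disc diagram in which each face is a simple closed path in a copy, and faces sharing an edge belong to distinct copies~\cite[Lemma~2.4]{GS}. Greendlinger's lemma~\cite[Chapter~V]{LS} therefore holds: a nonempty reduced word which is trivial in $\Gamma$ contains more than half of the word of a simple closed path in some $\Theta_m$.
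\item[(S3)] (Strebel, see~\cite[Theorem~2.12]{GS}.) Let the boundary of a disc diagram be cut into two sides at two corners. Suppose that faces without exterior arcs have at least seven arcs, and that faces whose only exterior arc lies in one side have at least four interior arcs. Then either there is only one face, or the two corners are inner vertices of the exterior arcs of two distinct faces, each bounded by one exterior and one interior arc.
\item[(S4)] The presentation of $\Gamma$ by free bases of the groups $\pi_1(\Theta_m)$ is aspherical, so $\Gamma$ is torsion-free. If $I$ is finite, $\Gamma$ is hyperbolic~\cite[Section~2]{Gru}.
\end{enumerate}

A face $\Pi$ satisfies the hypotheses of (S3) if its interior arcs are shorter than $|\partial\Pi|/100$ and it meets the sides along geodesics. Indeed, a geodesic in $\partial\Pi$ has length at most $|\partial\Pi|/2$.

\begin{lem}\label{lem:gate}
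Let $\gamma$, $\gamma'$ be geodesics with a common initial vertex, which meet a copy $\Theta$ only at their terminal vertices $a$, $b$. Then $\dist(a,b)<\eps(\Theta)$.
\end{lem}

\begin{proof}
We may assume that $a\ne b$ and that $\gamma$, $\gamma'$ share only their initial vertex. Close them up by a geodesic in $\Theta$, and take a diagram as in (S2). Consider its subdiscs bounded by $\gamma$, $\gamma'$, and a simple path $\delta$ of the diagram from $a$ to $b$ which maps into $\Theta$. Choose one with the fewest faces.

No face of this subdisc with an edge on $\delta$ belongs to $\Theta$. Otherwise we could replace that edge by the rest of the boundary of the face, and extract a simple path from $a$ to $b$. This path would cut off a smaller subdisc. Hence, by (S1), the arcs of a face $\Pi$ along $\delta$ are shorter than both $|\partial\Pi|/100$ and $\eps(\Theta)$.

Attach along $\delta$ an auxiliary face, bounded by $\delta$ and two new edges which join $a$ and $b$ to a new corner. The other corner is the initial vertex of $\gamma$. Then (S3) shows that $\delta$ is a single arc, so it is shorter than $\eps(\Theta)$.
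\end{proof}

Overlap estimates like the first part of the next lemma also appear in~\cite{Yu}.

\begin{lem}\label{lem:structure}
\textup{(1)} Any copy $\Theta^0$ is the first term of an enumeration of all copies, in which each copy $\Theta$ meets the union of the earlier ones inside a ball of $\Theta$ of radius $3\eps(\Theta)$.

\textup{(2)} There are pairwise disjoint sets of vertices $\Theta^+\subset\Theta$, one for each copy, with the following property. If for every $\Theta$ we remove the edges of $\Theta$ with both ends in $\Theta^+$, what remains of the Cayley graph is a forest.
\end{lem}

\begin{proof}
Fix a vertex $o\in\Theta^0$, write $|v|=\dist(o,v)$, and put
\[
r(\Theta)=\dist(o,\Theta)+2\eps(\Theta),\qquad \Theta^+=\{v\in\Theta\mid |v|>r(\Theta)\}.
\]
Let $a\in\Theta$ be nearest to $o$. By Lemma~\ref{lem:gate}, a geodesic from $o$ to $v\in\Theta$ enters $\Theta$ at distance less than $\eps(\Theta)$ from $a$. By convexity it then stays in $\Theta$. Thus $\Theta\setminus\Theta^+$ lies in the ball of radius $3\eps(\Theta)$ around $a$. Moreover, every geodesic from $o$ to a vertex of $\Theta^+$ ends with a segment in $\Theta$ longer than $\eps(\Theta)$. By (S1), it follows that the sets $\Theta^+$ are pairwise disjoint. As $\Theta^0$ is convex, it also follows that $\Theta^+\cap\Theta^0=\emptyset$ for $\Theta\ne\Theta^0$.

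Only finitely many copies have $r(\Theta)$ below a given bound, so we can list the copies other than $\Theta^0$ by increasing $r$. If $\Theta'\neq\Theta$ and $r(\Theta')\le r(\Theta)$, then $\Theta^+\cap\Theta'\subset\Theta^+\cap\Theta'^+=\emptyset$. This proves (1).

Since the Cayley graph is bipartite, each edge descends from a vertex $v$ to a vertex at distance $|v|-1$ from $o$. Suppose that two edges descend from $v$. Extend them to geodesics to $o$, and cut these where they first meet again. By (S2) and (S3), both edges lie on a face $\Pi$ bounded by segments of the two geodesics and at most one interior arc. Each segment has length at most $|\partial\Pi|/2$, so each has length at least $0.49\,|\partial\Pi|$. If $\Theta$ is the copy containing $\Pi$, we get $|v|\ge\dist(o,\Theta)+49\eps(\Theta)$, and both edges have their ends in $\Theta^+$. So after the removal at most one edge descends from each vertex, which proves (2).
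\end{proof}

\section{Construction of the group and the cocycle}

\subsection{Layered expanders}

Fix a prime $\ell>10^4$ with $\ell\equiv1\bmod4$. Put $d=\ell-1$ and $\rho=2\sqrt\ell+2$, so that $\rho\le d/40$. Let $q\equiv 1\bmod 4$ be a large prime modulo which $\ell$ is not a square. By~\cite{LPS}, the group $\PGL_2(\F_q)$ has a bipartite $(\ell+1)$-regular Cayley graph with girth at least $2\log_\ell q$ and second largest eigenvalue at most $2\sqrt\ell$. Omitting one pair $t^{\pm1}$ of generators leaves a bipartite $d$-regular graph $Y_q$ with second largest eigenvalue at most $\rho$. In particular $Y_q$ is connected, of diameter $O(\log q)$.

For $m\ge1$ choose such a prime $q_m$ with $\log q_m\ge3^m$. Let $\Theta_m$ be the following graph on $\PGL_2(\F_{q_m})\times\Z/3^m$. For each $i\in\Z/3^m$, the vertices $(y,i)$ form the $i$-th \emph{layer}, on which we put the graph $Y_{q_m}$. In addition there is a \emph{vertical} edge from $(y,i)$ to $(yt,i+1)$. Then $\Theta_m$ covers the Cayley graph above. So it is bipartite and $(\ell+1)$-regular, and the ratio of its diameter to its girth is bounded in $m$.

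We let $q_m$ grow so fast that the integer parts of $\eps(\Theta_m)$ exceed $1$ and increase strictly. Under these conditions Osajda's theorem~\cite[Theorem~2.7]{Osa} provides a $C'(1/100)$ labelling of $(\Theta_m)_m$ by a finite set.

Give the $i$-th layer the \emph{colour} $\kappa(i)\in\{0,1\}$, defined as the parity of the $3$-adic valuation of $i$ for $i\neq0$, with $\kappa(0)=0$. The condition $C'(1/100)$ survives when we add information to the labels. We may therefore assume that
\[
S=S_0\sqcup S_1\sqcup S_\uparrow\sqcup\{s_\infty\}.
\]
Here the edges in layers of colour $k$ have labels in $S_k$. The vertical edges, directed from layer $i$ to layer $i+1$, have labels in $S_\uparrow$. The letter $s_\infty$ is not used.

\subsection{Linear codes}\label{sec:codes}

Let $V$ be the $\F_2$-vector space of subsets of $S^\pm$. Call such a subset \emph{active} if it has $\ell+1$ elements. The proportion of active elements in $V$ is at most $|S^\pm|^{-1/2}\le1/100$. Define $w_m\colon\Theta_m\to V$ by letting $w_m(v)$ be the set of letters read on the edges leaving $v$. All values of $w_m$ are active.

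\begin{lem}[cf.~\cite{OA1,Yu}]\label{lem:codes}
For all large $m$ there is a linear subspace $C_m\subset V^{\Theta_m}$ containing $w_m$ such that
\begin{enumerate}
\item every $V$-valued function on a ball of radius $3\eps(\Theta_m)$ extends to an element of $C_m$;
\item every element of $C_m$ other than $w_m$ is active on at most one tenth of each layer.
\end{enumerate}
\end{lem}

\begin{proof}
Write $q=q_m$, and let $C_m$ be spanned by $w_m$ and $q$ independent uniformly random functions.

The graph $\Theta_m$ has at most $q^4$ vertices, so $\ell^{\girth(\Theta_m)/2-1}\le q^4$. A ball as in (1) thus has at most $2\ell^{3\eps(\Theta_m)}=O(q^{1/4})$ vertices. The probability that $q$ random vectors fail to span $\F_2^b$ is at most $2^{b-q}$. Hence (1) fails with probability at most $q^42^{O(q^{1/4})-q}$.

Each linear combination which involves a random function is uniformly distributed. A layer has $q^3-q$ vertices, so by Hoeffding's inequality (2) fails with probability at most $2^{q+1}3^m\exp(-(q^3-q)/100)$. Both bounds tend to zero.
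\end{proof}

\subsection{The groups}\label{sec:groups}

We choose $I=\{m_1<m_2<\cdots\}$ inductively, with $m_1$ so large that Lemma~\ref{lem:codes} holds for $m\geq m_1$. Let $\Gamma_n$ be the group defined by $\Theta_{m_1},\dots,\Theta_{m_n}$. It is hyperbolic, so it has finite asymptotic dimension~\cite{Roe} and hence property~A. Thus there are $R_n>0$ and nonnegative unit vectors $\eta_v\in\ell^2(\Gamma_n)$ for $v\in\Gamma_n$ such that
\begin{equation}\label{eq:property-A}
\begin{aligned}
\eta_v(x)&=0&&\text{if }\dist(v,x)>R_n,\\
\langle\eta_v,\eta_{v'}\rangle&\ge1-1/n&&\text{if }\dist(v,v')\le n.
\end{aligned}
\end{equation}
We take $m_{n+1}$ with $\girth(\Theta_{m_{n+1}})>2(2R_n+n)$.

From now on $\Gamma$ is the group defined by $(\Theta_m)_{m\in I}$, and $m$ ranges over $I$. By Greendlinger's lemma,
\begin{equation}\label{eq:injectivity-radius}
\text{the kernel of $\Gamma_n\to\Gamma$ has no nontrivial element of length at most $2R_n+n$.}
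\end{equation}

Call $\xi\colon\Gamma\to V$ \emph{admissible} if, for every $m$, its restriction to every copy of $\Theta_m$ lies in $C_m$. The admissible functions form a compact abelian group, on which $\Gamma$ acts by $(g\xi)(v)=\xi(g^{-1}v)$. Every element of $C_m$ extends to an admissible function. To see this, take the enumeration of Lemma~\ref{lem:structure} which starts with $\Theta_m$, and extend over one copy at a time by Lemma~\ref{lem:codes}(1).

Let $\xi_1,\xi_2,\dots$ be such extensions of all the elements of all the $C_m$. Each copy lies in one left coset of $\Gamma'=\langle S\setminus\{s_\infty\}\rangle$, and the cosets $s_\infty^k\Gamma'$ are distinct. So the function $\xi_0$ which equals $s_\infty^k\xi_k$ on $s_\infty^k\Gamma'$ for $k\ge1$, and vanishes elsewhere, is admissible. Let $D$ be the group generated by the translates of $\xi_0$, and let $X$ be its closure. Then $X$ is an infinite compact group of admissible functions, and each restriction map $X\to C_m$ is onto.

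Let $M$ be the Pontryagin dual of $X$. Define the group $H=\{\pm1\}\times M\times D$ by
\[
(\epsilon,\chi,\xi)(\epsilon',\chi',\xi')=(\epsilon\epsilon'\chi'(\xi),\chi\chi',\xi+\xi').
\]
It carries a natural action of $\Gamma$. The group $H\rtimes\Gamma$ is generated by $S$, the central element $z=(-1,1,0)$, the element $\xi_0$, and the finitely many characters of $X$ which depend only on $\xi(e)$.

The $\Gamma$-invariant direct summand
\[
B=\tfrac12(1-z)\,C^*_r(H)
\]
is a twisted group algebra of the $\F_2$-vector space $M\times D$, which has countably infinite dimension. Its commutator form is nondegenerate because $D$ is dense in $X$. A symplectic basis therefore identifies $B$ with the UHF algebra $M_{2^\infty}$. In particular $K_1(B)=0$, and the unique trace identifies $K_0(B)$ with $\Z[1/2]$. This trace restricts to the Haar measure on the unital invariant subalgebra $C^*(M)=C(X)$.

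\subsection{The cocycle}

By Marcus, Spielman, and Srivastava~\cite{MSS}, the edges of a bipartite $d$-regular graph can be given signs so that the signed adjacency matrix has norm at most $2\sqrt{d-1}\le\rho$. Let $\sigma_m$ be a $\{0,1\}$-valued function on the directed edges of $\Theta_m$ which vanishes on the vertical edges, and for which $(-1)^{\sigma_m}$ is such a signing of each layer. We regard $\sigma_m$ as a $1$-cochain.

There is a $\Z$-valued $1$-cochain $\alpha$ on the Cayley graph of $\Gamma$ such that
\begin{equation}\label{eq:flux}
\alpha-1000^m\sigma_m\ \text{ is a coboundary on every copy of }\Theta_m.
\end{equation}
Indeed, we can define $\alpha$ along an enumeration as in Lemma~\ref{lem:structure}(1). At each step the edges of the new copy on which $\alpha$ is already defined form a forest, and every cochain on a forest is a coboundary. On edges outside all copies we put $\alpha=0$.

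For $w$ in the kernel of $F(S)\to\Gamma$, let $c(w)$ be the sum of $\alpha$ along the closed path from $e$ which reads $w$. The closed paths in copies generate the first homology of the Cayley graph. So by~\eqref{eq:flux} the sums of $\alpha$ along closed paths are invariant under translation, and $c$ is a homomorphism which is invariant under conjugation by $F(S)$.

Choose a section $g\mapsto\tilde g$ of $F(S)\to\Gamma$ which fixes $e$ and the letters, and commutes with inversion. Then
\[
\omega_0(g,h)=c\bigl(\tilde g\,\tilde h\,(\widetilde{gh})^{-1}\bigr)
\]
is a normalized $\Z$-valued $2$-cocycle. For $\theta\in\R$ we put
\[
\omega^\theta=e^{i\theta\omega_0},\qquad A_\theta=B\rtimes_{r,\omega^\theta}\Gamma .
\]
The relations among the $u_g$ say precisely that the homomorphism $s\mapsto u_s$ on $F(S)$ sends each $w$ in the kernel to $e^{i\theta c(w)}$. Hence the regular representation induced from a representation of $B$ on $\mathcal H$ can be written on $\ell^2(\Gamma)\otimes\mathcal H$ as
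\begin{equation}\label{eq:regular}
b(\delta_v\otimes\zeta)=\delta_v\otimes(v\cdot b)\zeta,\qquad
u_s(\delta_{vs}\otimes\zeta)=e^{i\theta\alpha(v,s)}\delta_v\otimes\zeta .
\end{equation}
Applied to the evaluation at $\xi\in X$, the same formulas give a representation $\pi_\xi$ on $\ell^2(\Gamma)$ of the subalgebra $C(X)\rtimes_{r,\omega^\theta}\Gamma\subset A_\theta$. The family $(\pi_\xi)_{\xi\in X}$ is faithful on this subalgebra.

\begin{lem}\label{lem:parameters}
For each nonempty open interval there is $m_0$ with the following property. For every $J\subset I\cap[m_0,\infty)$, some $\theta$ in the interval satisfies
\begin{equation}\label{eq:switch}
\begin{aligned}
|e^{i1000^m\theta}-1|&\le 1/100&&(m\in J),\\
|e^{i1000^m\theta}+1|&\le 1/100&&(m\in I\setminus J,\ m\ge m_0).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
An interval of length $7\cdot1000^{-m}$ contains a closed interval of length $1000^{-m}/50$ on which the condition for $m$ holds. This length exceeds $7\cdot1000^{-m-1}$, so we can take nested intervals.
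\end{proof}

\section{K-theory of the deformed algebras}

\subsection{A spectral gap}\label{sec:gap}

In this subsection and the next, we fix $m_0$, $J$, and $\theta$ satisfying~\eqref{eq:switch}.

Given $\xi\in X$, call the edge $(v,s)$ \emph{open} if $\xi(v)$ and $\xi(vs)$ are active, $s\in\xi(v)$, and $s^{-1}\in\xi(vs)$. At most $\ell+1$ open edges meet at any vertex. As in~\cite{Yu}, call a copy of $\Theta_m$ \emph{complete} if $\xi$ restricts to $w_m$ on it. All the edges of a complete copy are open, so it is a connected component of the graph of open edges. In particular distinct complete copies are disjoint.

We use three kinds of indicator functions in $C(X)$. Let $f_s$ indicate that $(e,s)$ is open. Let $e_m$ indicate that the base copy $\Theta_m$ is complete. Let $E_m$ indicate that $e$ lies in some complete copy of $\Theta_m$. Then $\pi_\xi(E_m)$ is the projection onto the union of the complete copies of $\Theta_m$, so $E_m$ commutes with every $f_su_s$. For $k=0,1$ put
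\[
T_k=\Bigl(1-\sum_{m<m_0}E_m\Bigr)\sum_{s\in S_k}(f_su_s+u_s^*f_s),\qquad W=\sum_{s\in S_\uparrow}f_su_s .
\]

\begin{prop}\label{prop:gap}
The spectrum of $T_k$ does not meet the interval $(d/4,\,0.99d)$. Let $P_k\in A_\theta$ be its spectral projection above this interval. For each $\xi\in X$ and each complete copy of $\Theta_m$ with $m\in J$, there are unit vectors $\varphi_i$ supported on the layers $i\in\Z/3^m$ of that copy, such that
\begin{enumerate}
\item $\pi_\xi(P_k)$ is the projection onto the closed span of the $\varphi_i$ with $\kappa(i)=k$, taken over all these copies;
\item $|\langle\pi_\xi(W)\varphi_{i+1},\varphi_i\rangle|\ge1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\xi$, and first consider the vertices outside the complete copies. There the entries of $\pi_\xi(T_k)$ are dominated in absolute value by the adjacency matrix of the open edges with labels in $S_k$. We split this matrix by Lemma~\ref{lem:structure}(2). One part comes from a forest of degree at most $\ell+1$, and has norm at most $2\sqrt\ell\le\rho$. The other part is a direct sum, over the layers of the incomplete copies, of adjacency matrices of subgraphs on active vertices.

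By Lemma~\ref{lem:codes}(2), at most one tenth of such a layer is active. A unit vector supported there has squared inner product at most $1/10$ with the constant unit vector of the layer. So each summand has norm at most $d/10+\rho$. Altogether this part of $\pi_\xi(T_k)$ has norm at most $d/10+2\rho\le d/4$.

On complete copies with $m<m_0$ the operator vanishes. Take a complete copy with $m\ge m_0$, and put $\mu=e^{i1000^m\theta}$. By~\eqref{eq:flux}, conjugating by a diagonal unitary replaces $\alpha$ by $1000^m\sigma_m$ on this copy. Then $\pi_\xi(W)$ acts by a permutation which carries layer $i+1$ onto layer $i$. The operator $\pi_\xi(T_k)$ acts on each layer of colour $k$ by the Hermitian adjacency matrix $Y(\mu)$ with weights $\mu^{\pm\sigma_m}$, and vanishes on the other layers.

If $m\notin J$, then $\norm{Y(\mu)-Y(-1)}\le d/100$, so $\norm{Y(\mu)}\le\rho+d/100\le d/4$. If $m\in J$, then $\norm{Y(\mu)-Y(1)}\le d/100$. In this case $Y(\mu)$ has one simple eigenvalue in $[0.99d,d]$, and its other eigenvalues are at most $d/4$. We let $\varphi_i$ be a unit eigenvector for the top eigenvalue. This proves the spectral gap and (1).

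Let $\mathbf 1_i$ be the constant unit vector of layer $i$, and put $a=|\langle\varphi_i,\mathbf 1_i\rangle|^2$. Then
\[
0.99d\le\langle Y(\mu)\mathbf 1_i,\mathbf 1_i\rangle\le ad+(1-a)d/4,
\]
so $1-a\le1/75$. After adjusting the phase we have $\norm{\varphi_i-\mathbf 1_i}\le1/5$. Since $\pi_\xi(W)\mathbf 1_{i+1}=\mathbf 1_i$, we obtain (2).
\end{proof}

\subsection{A $3$-adic relation}

Consider the projection $P=P_0+P_1$ and the number
\[
\nu_J=\sum_{m\in J}\frac{3^m}{|C_m|}\in\Z_3 .
\]
Since $|C_m|$ is a power of $2$, the term for $m$ has valuation exactly $m$. Thus distinct sets $J$ give distinct numbers $\nu_J$.

\begin{prop}\label{prop:relation}
In the $3$-adic completion of $K_0(A_\theta)$ we have $\widehat{[P]}=\nu_J\widehat{[1]}$.
\end{prop}

\begin{proof}
Let $\iota\colon\Z[1/2]=K_0(B)\to K_0(A_\theta)$ be induced by the inclusion. For $j\ge1$ write
\[
P=\sum_{m\in J,\ m\le j}PE_m+P^{>j}.
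\]
It suffices to show that $[PE_m]=\iota(3^m/|C_m|)$ for $m\in J$, and that $[P^{>j}]\in3^jK_0(A_\theta)$. All operator identities below are checked in the representations $\pi_\xi$.

For each vertex $v$ of the base copy $\Theta_m$, choose a path in it from $e$ to $v$. If this path reads $s_1\cdots s_n$, put $x_v=e_mu_{s_1}\cdots u_{s_n}$. Then $\pi_\xi(x_v)$ sends $\delta_{gv}$ to a unimodular multiple of $\delta_g$ if $g\Theta_m$ is complete, and to zero otherwise. As complete copies are disjoint, the elements $x_v^*x_{v'}$ are matrix units. They span a matrix algebra with unit $E_m$, whose minimal projections are equivalent to $e_m$.

This algebra contains each $f_su_sE_m$. Indeed, $x_vf_su_sx_{v'}^*$ is a scalar multiple of $e_m$, because the sum of $\alpha$ along a closed path in $g\Theta_m$ does not depend on $g$. Hence it contains $PE_m$, which has rank $3^m$ in it by Proposition~\ref{prop:gap}. Since $X\to C_m$ is onto, $e_m$ has trace $1/|C_m|$ in $B$. Thus $[PE_m]=3^m[e_m]=\iota(3^m/|C_m|)$.

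By Proposition~\ref{prop:gap}(2), the element $PWP$ is invertible in the corner cut out by $P$. Let $U$ be its unitary part. Then $\pi_\xi(U)$ sends $\varphi_{i+1}$ to a multiple of $\varphi_i$. Put $N=3^{j+1}$. For a word $\mathbf k=(k_0,\dots,k_{N-1})$ in the two colours, the projection
\[
Q_{\mathbf k}=P^{>j}\prod_{n=0}^{N-1}U^nP_{k_n}U^{-n}
\]
selects, in the copies with $m>j$, the vectors $\varphi_i$ with $\kappa(i+n)=k_n$ for all $0\leq n<N$.

We claim that this word determines $i$ modulo $3^j$, independently of $m>j$. Suppose that the integers $i$, $i'$ represent layers of two such graphs, and that $i-i'$ has valuation $a<j$. Choose $0\le n<N$ with $i+n\equiv3^{a+1}\bmod3^{a+2}$. Then $i+n$ has valuation $a+1$ and $i'+n$ has valuation $a$. Both valuations are at most $j$, so the two colours differ. This proves the claim.

For $r\in\Z/3^j$, let $Q_r$ be the sum of the $Q_{\mathbf k}$ over the words which occur with $i\equiv r$. These projections are mutually orthogonal, their sum is $P^{>j}$, and $UQ_rU^*=Q_{r-1}$. Hence $[P^{>j}]=3^j[Q_0]$.
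\end{proof}

\subsection{The class of the unit}

We must exclude the possibility that $\widehat{[1]}$ has finite order. The trace of $A_\theta$ does not help, since we have no bound on its range. Instead we lift to the groups $\Gamma_n$ by localizing the operator norm, as was done for graphs of large girth in~\cite{WY}.

\begin{prop}\label{prop:unit}
For every $\theta\in\R$ and every integer $a\ge0$ we have $3^a[1]\notin3^{a+1}K_0(A_\theta)$. Consequently $\widehat{[1]}$ has infinite order.
\end{prop}

\begin{proof}
Pull back the action, $\alpha$, and $\omega^\theta$ to $\Gamma_n$, and put $A^{(n)}=B\rtimes_{r,\omega^\theta}\Gamma_n$. We represent $A_\theta$ and $A^{(n)}$ by~\eqref{eq:regular}, using one faithful representation of $B$. A finite sum $y=\sum_wb_ww$ in the algebraic crossed product of $B$ by $F(S)$ has images $y_\infty\in A_\theta$ and $y_n\in A^{(n)}$, given by $s\mapsto u_s$. Let $n$ be at least the length of every $w$ which occurs.

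By~\eqref{eq:injectivity-radius}, the compression of $y_n$ to a ball of radius $R_n$ in $\Gamma_n$ agrees with the compression of $y_\infty$ to the image of that ball in $\Gamma$. For $x\in\Gamma_n$, let $h_x$ be the multiplication by the function $v\mapsto\eta_v(x)$ from~\eqref{eq:property-A}. It is supported in such a ball, and $\sum_xh_x^2=1$. So $\sum_xh_xy_nh_x$ has norm at most $\norm{y_\infty}$. This operator is obtained from $y_n$ by multiplying its $(v,v')$ entry by $\langle\eta_v,\eta_{v'}\rangle$. Therefore
\[
\norm{y_n}\le\norm{y_\infty}+\frac1n\sum_w\norm{b_w}.
\]
It follows that $y_\infty\mapsto(y_n)_n$ defines a unital $*$-homomorphism
\[
A_\theta\to\prod_nA^{(n)}\Big/\bigoplus_nA^{(n)}.
\]
Projections over this quotient, and equivalences between them, lift to $A^{(n)}$ for all large $n$. Hence it is enough to prove that $3^a[1]\notin3^{a+1}K_0(A^{(n)})$ for each $n$.

By Lafforgue's theorem~\cite{Laf}, the hyperbolic group $\Gamma_n$ satisfies the Baum--Connes conjecture with coefficients. Let $Z$ be the universal cover of its finite aspherical presentation complex, and write $k_*=K^{\Gamma_n}_*(\,\cdot\,;B\otimes\cptops)$. The assembly map identifies $k_0(Z)$ with $K_0(A^{(n)})$. On the $0$-skeleton it gives the map $\iota\colon K_0(B)\to K_0(A^{(n)})$ induced by the inclusion.

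The group $k_0(Z^{(1)},Z^{(0)})$ is a direct sum of copies of $K_1(B)=0$. The group $k_0(Z,Z^{(1)})$ is a direct sum of copies of $K_0(B)=\Z[1/2]$. By the exact sequences of these pairs, the cokernel of $\iota$ embeds in the latter group, and so it is torsion-free. If $3^a[1]=3^{a+1}x$, then $x$ must lie in the image of $\iota$. Applying the canonical trace of $A^{(n)}$ gives $1/3\in\Z[1/2]$, a contradiction.
\end{proof}

\subsection{Failure of the K-theory isomorphism}

\begin{thm}\label{thm:main}
There are a finitely generated group $G$ and a $\Z$-valued $2$-cocycle $\omega_0$ on $G$ with the following property. Put $\omega^\theta=e^{i\theta\omega_0}$. As $\theta$ runs through any nonempty open interval, the groups $K_0(C^*_{r,\omega^\theta}(G))$ fall into continuum many isomorphism classes, and so do the groups $K_1(C^*_{r,\omega^\theta}(G))$. In particular~\eqref{eq:invariance} fails for $A=C^*_r(G)$.

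The same conclusion holds for the groups $K_0(A_{\omega^\theta})$, where $A=M_{2^\infty}\rtimes_r\Gamma$ and $\Gamma$ is the finitely generated torsion-free group of Section~\ref{sec:groups}.
\end{thm}

\begin{proof}
We begin with the second assertion, for which $A_{\omega^\theta}=A_\theta$. Given the interval, take $m_0$ as in Lemma~\ref{lem:parameters}. For each $J\subset I\cap[m_0,\infty)$ choose $\theta_J$ in the interval satisfying~\eqref{eq:switch}. Propositions~\ref{prop:relation} and~\ref{prop:unit} give
\[
\nu_J\in\Sigma\bigl(K_0(A_{\theta_J})\bigr).
\]
There are continuum many distinct numbers $\nu_J$. The algebras are separable, so their K-groups are countable. By Section~\ref{sec:invariant}, each isomorphism class accounts for only countably many $\nu_J$. Hence there are continuum many classes.

For the first assertion take $G=(H\rtimes\Gamma)\times\Z$, and pull back $\omega_0$ from $\Gamma$. Then $A_\theta\otimes C^*(\Z)$ is a direct summand of $C^*_{r,\omega^\theta}(G)$. So $K_0(A_\theta)$ is a direct summand of both K-groups of this algebra. For $\theta=\theta_J$, the invariant $\Sigma$ of each of them contains $\nu_J$, and the same count applies.
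\end{proof}

\subsection{Torsion-free groups}

In this subsection only, we use the following result of the preprint~\cite[Theorem~1.1]{OA2}. There are a finitely generated torsion-free group $L$, a subgroup $\Z^2\subset L$, and a class in $H^2(L;\Z)$ restricting to a generator of $H^2(\Z^2;\Z)$, such that the Bott class $\beta\in K_0(C^*(\Z^2))$ maps to zero in $K_0(C^*_r(L))$.

\begin{thm}\label{thm:torsion-free}
Let $\mathcal E$ be a countable subset of $\R\setminus2\pi\Q$. There are a torsion-free group $G'$ with two generators and a $\Z$-valued $2$-cocycle $\omega_0$ on $G'$ such that $K_0(C^*_{r,\omega^\theta}(G'))\not\simeq K_0(C^*_r(G'))$ for all $\theta\in\mathcal E$.
\end{thm}

\begin{proof}
Let $\omega_0$ represent the above class on $L$, and let $i_\theta\colon C^*_{r,\omega^\theta}(\Z^2)\to C^*_{r,\omega^\theta}(L)$ be the inclusion. On $K_0$, the kernel of $i_0$ is $\Z\beta$. For $\theta\in\mathcal E$ the map $i_\theta$ is injective on $K_0$, because the trace is injective on $K_0$ of an irrational rotation algebra~\cite{PV}.

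For an infinite set $\mathcal P$ of primes, let $R\subset\Q$ be the subgroup generated by the numbers $1/p$ for $p\in\mathcal P$. Consider the torsion-free group
\[
G_{\mathcal P}=(L\times\Q)*_{\Z^2\times R}(L\times\Q),
\]
and pull back $\omega_0$ along the natural map $G_{\mathcal P}\to L$.

For a $*$-homomorphism $f\colon A'\to A''$, let $N(f)$ be the $K_1$-group of the mapping cone of $(f,f)\colon A'\to A''\oplus A''$. It fits into an exact sequence
\[
K_0(A')\to K_0(A'')^2\to N(f)\to K_1(A')\to K_1(A'')^2 .
\]
If $f$ is a unital inclusion of separable algebras with a faithful conditional expectation, then $N(f)$ is isomorphic to $K_0$ of the reduced free product $A''*_{A'}A''$~\cite{FG}. Hence $K_0(C^*_{r,\omega^\theta}(G_{\mathcal P}))\simeq N(i_\theta\otimes j)$, where $j\colon C^*(R)\to C^*(\Q)$ is the inclusion.

The trivial characters split this group as $N(i_\theta)\oplus N(i_\theta\otimes j_0)$, where $j_0$ is the inclusion of the augmentation ideals. These ideals are inductive limits of copies of $C_0(\R)$, with $K_1$-groups $R$ and $\Q$. So $N(i_\theta\otimes j_0)$ maps onto
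\[
\ker\bigl(K_0(C^*_{r,\omega^\theta}(\Z^2))\otimes R\to K_0(C^*_{r,\omega^\theta}(L))\otimes\Q\bigr)
\]
with divisible kernel, and this extension therefore splits. The displayed group is isomorphic to $R$ for $\theta=0$, and vanishes for $\theta\in\mathcal E$.

The Higman--Neumann--Neumann construction~\cite[Theorem~IV.3.1]{LS} embeds $G_{\mathcal P}$ in a torsion-free group $G'$ with two generators, by three successive HNN extensions over free (possibly trivial) subgroups. At each step the class of $\omega_0$ extends, since $H^2$ of a free group vanishes. The reduced algebra of a free group has $K_0=\Z[1]$ and free abelian $K_1$. So by Pimsner's exact sequence~\cite{Pim}, each step adds a free abelian summand to $K_0$. We conclude that
\[
K_0(C^*_{r,\omega^\theta}(G'))\simeq N(i_\theta)\oplus(\text{divisible})\oplus(\text{free})\oplus
\begin{cases}R&(\theta=0),\\0&(\theta\in\mathcal E).\end{cases}
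\]

For an element $x$ of an abelian group $K$, let $\Div(x)$ be the set of primes $p$ with $x\in pK$. The groups $N(i_\theta)$ are countable and do not depend on $\mathcal P$. We can thus choose $\mathcal P$ different from $\Div(x)$ for all $x\in N(i_\theta)$ and all $\theta\in\mathcal E$. For $\theta\in\mathcal E$, each set $\Div(x)$ in the displayed $K_0$-group is either finite or equal to such a set, so it differs from $\mathcal P$. For $\theta=0$, the element $1\in R$ has $\Div(1)=\mathcal P$.
\end{proof}

\section{Concluding remarks}

\begin{rmk}
Yamashita's theorem applies to each hyperbolic group $\Gamma_n$, so the groups $K_*(B\rtimes_{r,\omega^\theta}\Gamma_n)$ do not depend on $\theta$. By Theorem~\ref{thm:main}, the validity of~\eqref{eq:invariance} does not pass to direct limits of groups along surjections.
\end{rmk}

\begin{rmk}
The group $\Gamma$ is not finitely presented. It is not exact either, since its Cayley graph contains expanders. Our arguments do not decide whether~\eqref{eq:invariance} holds for all exact groups, or for the twisted group algebras of all finitely presented groups.
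\end{rmk}

\end{document}
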